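# A Gross–Zagier formula for U(n) × U(n+1) over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Gross–Zagier formula, in arbitrarily high rank, for Rankin–Selberg $L$-functions with root number $-1$ over function fields. The representation of $\mathrm{GL}_n$ is unramified, and that of $\mathrm{GL}_{n+1}$ has arbitrary conductor. The first central derivative is an intersection number of two diagonal cycles on a moduli stack of unitary Shtukas with one leg. Shtukas with $r$ legs give the derivatives of all odd orders $r$. This is a function field form of the arithmetic Gan–Gross–Prasad identity, with every place included, and it supplies the sign missing from the higher period formula of Liu and Wang.

## 1. Introduction

### 1.1. Background and motivation

**1.1.1. Root number $-1$.** When an $L$-function has root number $-1$, one expects its central derivative to be the height of a cycle. The model is the formula of Gross and Zagier [GZ]. In higher rank, Gan, Gross and Prasad [GGP, §27] proposed the diagonal cycle for $U(n)\times U(n+1)$. W. Zhang [Z1] and Rapoport–Smithling–Zhang [RSZ] recast this as an identity between intersection numbers on an integral model and the derivative of the Jacquet–Rallis relative trace formula [JR].

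**1.1.2. Function fields.** Over a function field one can vary the number of legs. For $\mathrm{PGL}_2$, this gives all central derivatives, for both signs [YZ1, YZ2, Bi].

In higher rank, Liu and Wang [LW] obtained higher derivatives from a Clifford action on geometric periods, with an explicit formula for $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$. Their work was continued in [W1, W2, CW]. These papers concern split groups and unramified parameters. The symplectic $L$-functions that occur there have root number $+1$, so their odd central derivatives vanish.

For unitary groups, Yun has announced a local result, the higher arithmetic fundamental lemma ([Y2]; see also [Z2, Remark 6.5]). We prove a global formula with root number $-1$.

### 1.2. Main result

Let $q$ be odd. Let $\nu:C'\to C$ be an étale double cover of smooth projective geometrically connected curves over $k=\mathbb F_q$. Write $F'/F$ for the function fields, $\eta$ for the quadratic character, and $g'$ for the genus of $C'$. Fix:

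- an odd integer $n\ge1$, and put $m=n+1$;
- an effective divisor $\Sigma$ on $C$, not necessarily reduced, with $\eta(\Sigma)=-1$, and put $\Sigma'=\nu^*\Sigma$;
- an auxiliary place $v\notin\Sigma'$ of $F'$, split over $F$.

**1.2.1. Geometric result.** In §4 we define a stack $\mathrm{Sht}^r_G\to C'^r$ of Shtukas for $G=U(n)\times U(m)$, with newform level $\Sigma$ and Iwahori level at $v$. The legs run over the whole curve. The diagonal cycle has two natural lifts $Z_1^r,Z_2^r$ to Iwahori level, both of middle dimension $nr$. We also define a space $\mathbb T$ of Hecke operators. For $T\in\mathbb T$, let $\mathbb J(T,s)$ be the Jacquet–Rallis distribution of §5.

**Theorem 1.1.** *Let $T\in\mathbb T$ and $r\ge0$. The intersection defining $\langle Z_1^r,TZ_2^r\rangle$ is a projective $k$-scheme. This number vanishes for even $r$, and*
$$\sum_{r\ \mathrm{odd}}\langle Z_1^r,TZ_2^r\rangle\frac{(s\log q)^r}{r!}=\varepsilon\, q^{ns\deg\Sigma}\,\mathbb J(T,s),\qquad \varepsilon=-\eta(\det\nu_*\mathcal O_{C'})^{m/2}.$$

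**1.2.2. Arithmetic result.** Let $\Pi=\Pi_n\boxtimes\Pi_m$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n\times\mathrm{GL}_m$ over $F'$.

**Assumption 1.2.**

1. The Asai $L$-functions $L(s,\Pi_n,\mathrm{As})$ and $L(s,\Pi_m,\mathrm{As}\otimes\eta)$ have poles at $s=1$.
2. $\Pi_n$ is everywhere unramified, and $\Pi_m$ has conductor $\Sigma'$ and unramified central character.

The first condition is the usual criterion for $\Pi$ to come from a product of unitary groups. The root number is $\eta(\Sigma)^n$, which explains our conditions on $n$ and $\Sigma$. Using the complete $L$-function, put
$$\mathcal L(s,\Pi)=q^{(nm(g'-1)+n\deg\Sigma)s}\,L(s+\tfrac12,\Pi_n\times\Pi_m).$$

**Theorem 1.3.** *Under Assumption 1.2, $\mathbb T$ contains a projector onto $\Pi$ in the sense of §6.1. For every such projector $T$,*
$$\sum_{r\ \mathrm{odd}}\langle Z_1^r,TZ_2^r\rangle\frac{(s\log q)^r}{r!}=\beta_\Pi\,\alpha_v(s)\,\mathcal L(s,\Pi).$$
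*Here $\beta_\Pi\neq0$ is the period ratio (6.2), which is independent of $v$, and $\alpha_v\in\mathbb C[q_v^{\pm s}]$ is the local factor (6.3). If $n\ge3$, then*
$$\alpha_v(0)=q_v^{-n}\bigl(1+O_n(q_v^{-1/2})\bigr).$$

Comparing Taylor coefficients gives the following.

**Corollary 1.4.** *We have*
$$\langle Z_1^1,TZ_2^1\rangle\log q=\beta_\Pi\,\alpha_v(0)\,L'(\tfrac12,\Pi_n\times\Pi_m).$$
*Suppose that $n\ge3$ and that $q_v$ is large in terms of $n$. Then $\beta_\Pi\alpha_v(0)\ne0$, and the order of vanishing of $L(s,\Pi_n\times\Pi_m)$ at $s=1/2$ is the least $r$ with $\langle Z_1^r,TZ_2^r\rangle\neq0$.*

For $r=1$, the generic fibers are disjoint $(n-1)$-cycles on a $(2n-1)$-fold over $F'$. The left side is the sum of their local intersection numbers over all places.

**Remark 1.5.** The intersections are proper, but $\mathrm{Sht}^r_G$ is not. We do not prove that these numbers depend only on rational equivalence classes; that requires an analysis of the boundary. Thus we prove the numerical identity, but not the assertion of [GGP] that the diagonal cycle is non-zero in the Chow group.

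### 1.3. Outline of the proof

**1.3.1. Finite schemes.** In §3 we prove an intersection formula attached to a double cover of a finite planar scheme. The passage from lattices to ideals and the use of a small map go back to Yun [Y1]. The use of a correspondence whose eigenvalues produce derivatives comes from [YZ1]. At unramified places our formula is a version of the lemma announced in [Y2]. We give a complete proof using Hilbert schemes of points.

**1.3.2. Diagonal cycles.** In §4 we show that the global intersection is a disjoint union of the schemes of §3. The two lifts at $v$ exclude all non-regular orbits; Iwahori level serves a similar purpose in [DZ]. At $\Sigma$, a polar decomposition reduces every conductor to the unramified local problem in one rank lower. This is in the spirit of the Cayley maps of [ZZ].

**1.3.3. The relative trace formula.** In §5 we express $\mathbb J$ through the same finite schemes, which proves Theorem 1.1.

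**1.3.4. Derivatives.** In §6 we isolate $\Pi$ by Hecke operators, following the idea of [YZ1, BLZZ], and show that the constants are non-zero.

## 2. Notations and conventions

### 2.1. General

A bar denotes the involution of a double cover. Degrees are taken over $k$. Sums over groupoids are weighted by $1/|\mathrm{Aut}|$. To an adelic matrix $g$ we attach the bundle $\mathcal G$ of row vectors $x$ with $xg$ integral, so that $|\det g|=q^{-\deg\mathcal G}$.

### 2.2. Intersection numbers

Let $\mathcal I=A\times_MB$, where $A,B,M$ are smooth Deligne–Mumford stacks with $\dim A+\dim B=\dim M$. Suppose that $\mathcal I$ is a projective scheme, and put $T^{\mathrm{vir}}=T_A+T_B-T_M$. The refined intersection class has degree
$$\int_{\mathcal I}c(T^{\mathrm{vir}})^{-1}\cap c_F(\mathcal I),\tag{2.1}$$
where $c_F$ is Fulton's canonical class ([Fu, Example 4.2.6], [Si, Theorem 4.6]). Hence the degree depends only on the scheme $\mathcal I$ and on the $K$-theory class of $T^{\mathrm{vir}}$ on $(\mathcal I_{\bar k})_{\mathrm{red}}$.

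### 2.3. Shtukas for a correspondence

Let $\mathcal H\rightrightarrows\mathcal N$ be a correspondence on a smooth stack. A *Shtuka with $r$ legs* is a chain $x_0\to\dots\to x_r$ in $\mathcal H$ with an isomorphism $x_0\cong\mathrm{Fr}(x_r)$.

Suppose the source map of $\mathcal H$ is smooth and representable. Since $d\mathrm{Fr}=0$, Shtukas then form a smooth Deligne–Mumford stack. Its tangent class is the sum of the $r$ relative tangent bundles of the source map.

## 3. Finite schemes and self-linked ideals

This section is independent of the curve. We state the formula in §3.1, deform the finite scheme in §3.2, and prove the formula in §3.3.

### 3.1. Statement

Call a finite $k$-scheme *planar* if it is Gorenstein of embedding dimension at most two. Let $Y$ be planar of degree $d$, and let $Y'\to Y$ be an étale double cover. Put $\eta(y)=1$ or $-1$ according as a closed point $y\in Y$ splits or not. For a subscheme $Z\subset Y$, put $\eta(Z)=\prod_y\eta(y)^{\mathrm{length}_yZ}$.

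Over a base $S$, an *ideal* always means one whose quotient is locally free over $S$. By Gorenstein duality, $J\mapsto\mathrm{Ann}\,J$ is an involution on ideals. It commutes with base change and exchanges rank and corank.

An ideal $J$ of $Y'_S$ is *self-linked* if $\bar J=\mathrm{Ann}\,J$. Suppose we are given such a $J$, a point $y\in Y'(S)$, a line bundle $L$ on $S$, and a surjection $J\to y_*L$. There is a unique self-linked ideal that agrees with the kernel away from $\bar y$. We call it a *modification* of $J$.

Let $\mathcal I^r(Y'/Y)$ be the projective scheme of Shtukas for this correspondence. It carries line bundles $L_1,\dots,L_r$. Define
$$\mathrm{Int}_r(Y'/Y)=\int_{\mathcal I^r(Y'/Y)}\prod_{i=1}^r c(L_i)\cap c_F\bigl(\mathcal I^r(Y'/Y)\bigr).$$

**Theorem 3.1.** *For every $r\ge0$,*
$$\mathrm{Int}_r(Y'/Y)=\sum_{Z\subset Y}\eta(Z)\,(d-2\deg Z)^r,$$
*where $Z$ runs over the closed subschemes of $Y$.*

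### 3.2. The universal family

Embed each component of $Y$ in the affine plane over its residue field, and let $X$ be the disjoint union of these planes. The cover extends to an étale cover $X'\to X$ that is trivial over $\bar k$.

Let $\mathcal B\subset X^{[d]}$ be the open locus of Gorenstein subschemes. In codimension two these are the local complete intersections. The scheme $\mathcal B$ is smooth of dimension $2d$. Let $\mathcal B^\circ$ be its locus of reduced subschemes.

We have three projective $\mathcal B$-schemes:

- $\mathcal N$, classifying self-linked ideals;
- $\mathcal H\rightrightarrows\mathcal N$, classifying their modifications;
- $\mathcal M=\bigsqcup_i\mathcal M_i$, classifying pairs $Z\subset Y$ with $\deg Z=i$.

Over $\bar k$, restriction to one sheet of $X'$ identifies $\mathcal N$ with $\mathcal M$. It identifies $\mathcal H$ with two copies of the scheme of triples $Z\subset Z^+\subset Y$ with $\deg Z^+=\deg Z+1$.

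**Lemma 3.2.** *The schemes $\mathcal M,\mathcal N,\mathcal H$ are smooth of dimension $2d$. The maps $\mathcal M\to\mathcal B$ and $\mathcal N\to\mathcal B$ are small, and are finite étale over $\mathcal B^\circ$.*

*Proof.* Work over $\bar k$. We use two facts from [ES]: the nested Hilbert scheme $X^{[i,i+1]}$ is smooth of dimension $2i+2$, and subschemes of length $a\ge1$ supported at a given point form a family of dimension $a-1$.

Let $\mathcal P$ be the space of pairs $(f,g)$ of polynomials on $X$ of degree at most a large constant. Let $\mathcal U$ classify triples $(f,g,Y)$, where $Y$ is an open and closed subscheme of $V(f,g)$ of degree $d$. Then $\mathcal U\to\mathcal P$ is étale. The map $\mathcal U\to\mathcal B$ is surjective, and it is smooth because $\mathcal U$ is open in the vector bundle of pairs vanishing on $Y$. So we may pull back to $\mathcal U$.

After this pullback, $\mathcal M_i$ is étale over $\{(f,g,Z):f,g\in I_Z\}$. This is a vector bundle of rank $\dim\mathcal P-2i$ over $X^{[i]}$, so it is smooth of dimension $\dim\mathcal P$. The same argument with $X^{[i,i+1]}$ applies to $\mathcal H$.

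Likewise $\mathcal M\times_{\mathcal B}\mathcal M$ becomes étale over the scheme of tuples $(f,g,Z_1,Z_2)$ with $f,g\in I_{Z_1\cup Z_2}$. Stratify it by the local lengths of $Z_1$, $Z_2$ and $Z_1\cup Z_2$. The dimension of a stratum is at most $\dim\mathcal P$ plus a contribution from each point of the support.

Suppose the three lengths at a point are $a\ge b$ and $c\ge a$. If $b=0$, or if $a=b=c$, the contribution is $2+(a-1)-2a=1-a$. Otherwise it is at most $a+b-2c<0$. So every stratum has dimension at most $\dim\mathcal P$, and equality forces $Z_1\cup Z_2$ to be reduced.

In that case a general pair $(f,g)$ has reduced zero scheme, by Bertini. Thus the part of $\mathcal M\times_{\mathcal B}\mathcal M$ over $\mathcal B\setminus\mathcal B^\circ$ has dimension less than $2d$. This proves smallness. The assertion over $\mathcal B^\circ$ is clear. ∎

**Lemma 3.3.** *On the reduced geometric fiber of $\mathcal H$ over $Y$, we have $T_{\mathcal H}-T_{\mathcal N}=1-L$ in $K$-theory, where $T_{\mathcal N}$ is pulled back along the source map.*

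*Proof.* Use the sheet of $X'$ that contains $y$. Choose a resolution $0\to P_1\to P_0\to I_Z\to0$ by vector bundles on $\mathcal N\times X$. Choose also generators $f,g$ of the universal ideal near $\{Y\}\times Y\subset\mathcal B\times X$.

Near the fiber, $\mathcal H$ is the locus in $\mathbb P(P_0)$ where $P_1\oplus\mathcal O^2\to L$ vanishes. This section is regular, by Lemma 3.2. Therefore, on the fiber,
$$T_{\mathcal H}-T_{\mathcal N}=2+(P_0^\vee L-1)-(P_1^\vee+2)L.$$
On the reduced fiber, $y$ is locally constant. The derived restriction of $\mathcal O_Z$ to $y$ is the Koszul complex $\mathcal O_Z\to\mathcal O_Z^2\to\mathcal O_Z$ of vector bundles on the base, and its class is zero. Hence $P_0-P_1=1$, and the lemma follows. ∎

### 3.3. Proof of Theorem 3.1

The scheme of Shtukas for $\mathcal H\rightrightarrows\mathcal N$ is $\mathcal H^r\times_{\mathcal N^{2r}}\mathcal N^r$. It lies over the discrete scheme $\mathcal B(k)$, and its part over $Y$ is $\mathcal I^r(Y'/Y)$. By Lemma 3.3, its virtual tangent class is $\sum_i(1-L_i)$. So by (2.1), $\mathrm{Int}_r(Y'/Y)$ is the degree of this part of the refined intersection.

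Let $p:\mathcal N\to\mathcal B$ be the projection. The class $[\mathcal H]$ acts on $Rp_*\overline{\mathbb Q}_\ell$. Since $\mathcal N$ is smooth and $p$ is proper, the relative Lefschetz formula [YZ1, Proposition A.12] gives
$$\mathrm{Int}_r(Y'/Y)=\mathrm{tr}\bigl([\mathcal H]^r\circ\mathrm{Fr},\,(Rp_*\overline{\mathbb Q}_\ell)_Y\bigr).\tag{3.1}$$

At a geometric point of $\mathcal B^\circ$, a self-linked ideal is a choice of one preimage of each of the $d$ points. The stalk is therefore $\bigotimes_y(\mathbf 1\oplus\eta_y)$, and $[\mathcal H]$ is the sum of the $d$ deck involutions. Let $\mathbb V_i$ be the summand in which exactly $i$ factors are of the form $\eta_y$. Then $[\mathcal H]$ acts on $\mathbb V_i$ by $d-2i$.

The local system $\mathbb V_i$ is also the direct image from $\mathcal M_i$ of the rank one local system $\eta^{(i)}$, pulled back from $\mathrm{Sym}^iX$.

By smallness, all these direct images are, up to shift, intermediate extensions from $\mathcal B^\circ$. Hence the decomposition and the eigenvalues persist over $\mathcal B$. The right side of (3.1) becomes
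$$\sum_i(d-2i)^r\,\mathrm{tr}\bigl(\mathrm{Fr},H^*(\mathcal M_{i,Y}\otimes\bar k,\eta^{(i)})\bigr).$$
The Grothendieck trace formula finishes the proof. ∎

## 4. Diagonal cycles on unitary Shtukas

We define the cycles in §4.1, solve a local lattice problem in §4.2, and compute the intersection in §4.3.

### 4.1. Geometric setup

**4.1.1. Moduli spaces.** We adapt the unitary Shtukas of [FYZ]. For a vector bundle $\mathcal E$ on $C'\times S$, let $\mathcal E^\dagger$ be the conjugate of $\mathcal Hom(\mathcal E,\mathcal O(\Sigma'))$. A hermitian form is a map $h:\mathcal E\to\mathcal E^\dagger$ with $h^\dagger=h$.

- $\mathrm{Bun}_n$ classifies hermitian bundles of rank $n$ with $h$ an isomorphism.
- $\mathrm{Bun}_m$ classifies hermitian bundles of rank $m$ with $\operatorname{coker}h$ a line bundle on $\Sigma'\times S$.

In both cases we add a full flag along $v\times S$. These are stacks of torsors under smooth group schemes over $C$, so they are smooth.

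A *modification* of $\mathcal E$ at $x\in C'(S)$ is given by a line bundle quotient $\mathcal E^\dagger|_x\to L$ such that $\mathcal E\to L$ is still surjective. Near $x$, replace $\mathcal E$ and $\mathcal E^\dagger$ by the two kernels. Duality then determines the new bundle near $\bar x$. For legs over $\nu(v)$, we view the flag as a lattice chain and modify all its members compatibly, as in the usual Iwahori model.

Let $\mathrm{Sht}^r_n$ and $\mathrm{Sht}^r_m$ be the resulting stacks of Shtukas, and put
$$\mathrm{Sht}^r_G=\mathrm{Sht}^r_n\times_{C'^r}\mathrm{Sht}^r_m.$$
Where no leg lies over $\nu(v)$, modifications form open subsets of projective bundles over $C'$. There the three stacks are smooth of dimensions $nr$, $mr$ and $2nr$, by §2.3. For reduced $\Sigma$, our model is an open part of the usual parahoric model.

**4.1.2. The cycles.** Let $\mathcal Ou$ be the trivial line bundle with $h(u,u)=1$. If $\mathcal F\in\mathrm{Bun}_n$ has flag $F_\bullet$, then $\mathcal F\oplus\mathcal Ou$ has two flags:
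$$\text{first: }\ \langle u\rangle\subset\langle u\rangle+F_1\subset\dots\subset\langle u\rangle+F_n,\qquad\text{second: }\ F_1\subset\dots\subset F_n\subset F_n+\langle u\rangle.$$
The rule $\mathcal F\mapsto(\mathcal F,\mathcal F\oplus\mathcal Ou)$ thus gives two maps $Z_1^r,Z_2^r:\mathrm{Sht}^r_n\to\mathrm{Sht}^r_G$.

**4.1.3. Hecke correspondences.** Let $D,D'$ be effective divisors on $C'$ such that $\nu_*(D+D')$ is reduced and prime to $\Sigma$ and $\nu(v)$. Their points are then split over $F$. Let $\mathbb T$ be the $\mathbb C$-span of the symbols $T_{D,D'}$.

An *isogeny of type $D$* is a flag-preserving isometry, defined away from $D+\bar D$, which near $D$ is an inclusion with cokernel a line bundle on $D\times S$. The correspondence $\mathrm{Sht}^r_G(D,D')$ classifies pairs of $G$-Shtukas with the same legs, together with compatible isogenies between their terms. These have type $D$ in rank $n$ and type $D'$ in rank $m$.

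We check that it is smooth of dimension $2nr$ away from $\nu(v)$. Near a point of $D+D'$ or its conjugate, one of the two isogenies is an isomorphism. The other, or its inverse, is locally $\phi=\mathrm{diag}(1,\dots,1,z):\mathcal E\to\mathcal E'$, with $z$ a uniformizer. Compatible modifications are pairs of quotients $\ell:\mathcal E|_x\to L$ and $\ell':\mathcal E'|_x\to L'$ for which the section
$$\ell'\phi|_{\ker\ell}\quad\text{of}\quad(\ker\ell)^\vee\otimes L'\tag{4.1}$$
vanishes. The zero locus is the blow-up of the total space of $\mathbb P(\mathcal E')$ at a point. So it is smooth, the section is regular, and §2.3 applies.

Put
$$\mathcal I^r=\mathrm{Sht}^r_G(D,D')\times_{\mathrm{Sht}^r_G\times\mathrm{Sht}^r_G}(Z_1^r\times Z_2^r).$$
We will see that $\mathcal I^r$ is projective and has no leg over $\nu(v)$. We define $\langle Z_1^r,T_{D,D'}Z_2^r\rangle$ as the degree of its refined intersection class, and extend linearly to $\mathbb T$.

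### 4.2. Lattices

An *invariant* is a pair $a=(P,\lambda)$ of the following kind.

- $P\in F'[t]$ is monic of degree $m$ with $P(0)\ne0$, and conjugation extends to $V=F'[t]/P$ by $\bar t=t^{-1}$.
- $\lambda:V\to F'$ is linear, commutes with conjugation, and satisfies $\lambda(1)=1$.

Put $u=1$ and $W=\ker\lambda$, and let $\gamma$ be multiplication by $t$. Put $(f,g)=\lambda(fg)$ and $h(f,g)=(f,\bar g)$.

Above each place of $F$ choose one place $y$ of $F'$, in such a way that $v$ and the points of $D+D'$ are chosen. Write $\mathcal O=\mathcal O_y$. Let $Q_y$ be the functor of pairs of lattices $(\mathcal F,\mathcal F')$ in $W_y$ that satisfy the following conditions, where $\Lambda=\mathcal F\oplus\mathcal Ou$ and $\Lambda'=\mathcal F'\oplus\mathcal Ou$.

1. We have $\Lambda\subset\Lambda'$, with colength one if $y\in D$ and zero otherwise. We have $\gamma\Lambda\subset\Lambda'$, with colength one if $y\in D'$ and zero otherwise.
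2. If $y\in\Sigma'$, then $\gamma$ also stabilizes $\mathcal F\oplus\varpi^{-1}\mathcal Ou$. Here $\varpi\in F$ is a local equation of $\Sigma$.
3. If $y=v$, the fiber of $\mathcal F$ has a flag for which $\gamma$ carries the first flag of $\Lambda$ to the second.

In families, colength one means that the quotient is a line bundle on $y\times S$. Call $a$ *admissible* if every $Q_y(\bar k)$ is non-empty.

**Lemma 4.1.** *There are finitely many admissible invariants, and $h$ is non-degenerate for each of them. Fix one. For every $y$, the functor $Q_y$ is the scheme of ideals of a planar finite $\mathcal O$-algebra $B_y$. We have $B_y=0$ for $y=v$ and for almost all $y$.*

*If $y$ is inert, conjugation acts on $B_y$. Conjugation of lattices corresponds to $J\mapsto\bar J$, and $\mathcal F\mapsto\mathcal F^\dagger$ corresponds to $J\mapsto\mathrm{Ann}\,\bar J$.*

*Proof.* Condition 1 bounds the poles of the coefficients of $P$ and of $\lambda(t^i)$ for $|i|\le n$. Conjugation gives bounds at the places that were not chosen. This proves finiteness.

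At $v$, condition 3 gives $F_j=\langle\gamma u,\dots,\gamma^ju\rangle$ by induction. So the flag is unique, $\Lambda=\mathcal O[t]$, and $\lambda(t^i)\equiv0$ for $1\le i\le n$. Then $\lambda(t^m)\equiv-P(0)$ is a unit, so $(\ ,\ )$ is perfect on $\mathcal O[t]$. In particular $h$ is non-degenerate, and $Q_v$ is a point.

For each $y$ we now find an order $R=\mathcal O[\theta]$ and $R$-lattices $\Lambda^-\subset\Lambda^+$ such that $Q_y$ classifies the $R$-lattices between them.

*Case $y\notin\Sigma'$.* If $y\notin D$, put $\theta=t$; then $\Lambda'=\Lambda$. If $y\in D$, put $\theta=t^{-1}$; then $\Lambda'=t\Lambda$. The colengths are determined by $\det\gamma$, so they are automatically correct. The remaining conditions are
$$\theta\Lambda\subset\Lambda,\qquad u\in\Lambda,\qquad\lambda(\Lambda')\subset\mathcal O.$$
Write $R^\perp$ for the dual of $R$ under $(\ ,\ )$. Then $\Lambda$ ranges between $\Lambda^-=R$ and $\Lambda^+$, where $\Lambda^+=R^\perp$ if $y\notin D$ and $\Lambda^+=t^{-1}R^\perp$ if $y\in D$.

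*Case $y\in\Sigma'$.* Write $\gamma x=Ax+c(x)u$ for $x\in W$, and $\gamma u=b+\delta u$. Put $e=b/\varpi$, so that $c(x)=\varpi(x,e)$. Admissibility makes $\delta$ and $\bar\delta$ units, and the conditions become
$$A\mathcal F=\mathcal F,\qquad e\in\mathcal F,\qquad c(\mathcal F)\subset\mathcal O.\tag{4.2}$$
From $\bar\gamma=\gamma^{-1}$ we get
$$E:=1-\bar AA=\varpi\,\bar e\otimes c,\qquad A\bar e=-\bar\delta e,\qquad E^2=(1-\delta\bar\delta)E.$$
Under (4.2) we have $\bar e\in\mathcal F$, so $E\in\varpi\,\mathrm{End}(\mathcal F)$ and $1-\delta\bar\delta\in\varpi\mathcal O$. Since $q$ is odd, the binomial series defines
$$\theta=A(1-E)^{-1/2}=A(\bar AA)^{-1/2}.$$
This operator is symmetric for $(\ ,\ )$ and satisfies $\bar\theta\theta=1$. Moreover $\theta\bar e$ is a unit multiple of $e$.

It follows that (4.2) is equivalent to the same conditions with $\theta$ in place of $A$. Indeed, either set of conditions gives $\bar e\in\mathcal F$, and hence $E\in\varpi\,\mathrm{End}(\mathcal F)$.

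The vector $e$ is cyclic for $\theta$: its span contains $\bar e$, so is $A$-stable, and $u$ is cyclic for $\gamma$. Thus $\mathcal F$ ranges between $\Lambda^-=Re$ and its dual $\Lambda^+$ under $\varpi(\ ,\ )$. By Nakayama's lemma $Re=\mathcal O[A]e$, so
$$\mathcal O[t]=\varpi\Lambda^-\oplus\mathcal Ou.\tag{4.3}$$

In both cases $R$ is monogenic, so $\Lambda^\pm$ are free of rank one over $R$. Hence $\Lambda^+/\Lambda^-$ is free of rank one over a quotient $B_y$ of $R$ by a non-zero-divisor. This algebra is planar, and intermediate lattices correspond to its ideals.

If $y$ is inert, then $R$ and $\Lambda^\pm$ are stable under conjugation. The hermitian form induces a perfect pairing on $\Lambda^+/\Lambda^-$, for which the adjoint of an element of $R$ is its conjugate. This gives the last assertion. ∎

For split $y$, put $B_{\bar y}=B_y$. Let $Y_a'=\mathrm{Spec}\prod B_y$, the product being over all places of $F'$. Conjugation acts freely on $Y_a'$. Let $Y_a$ be the quotient.

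At an inert place, the length of $B_y$ has the parity of $\mathrm{ord}_y\det(W,h)+n\,\mathrm{ord}_y\Sigma'$. The product formula for $\eta$ gives
$$\eta(Y_a)=\eta(\Sigma)^n=-1.\tag{4.4}$$

### 4.3. The intersection

**Proposition 4.2.** *There is an isomorphism $\mathcal I^r\cong\bigsqcup_a\mathcal I^r(Y_a'/Y_a)$, where $a$ runs over the admissible invariants. Moreover,*
$$\langle Z_1^r,T_{D,D'}Z_2^r\rangle=\sum_a\mathrm{Int}_r(Y_a'/Y_a).$$

*Proof.* An $S$-point of $\mathcal I^r$ consists of two Shtukas $\mathcal F_\bullet,\mathcal F'_\bullet$ and isogenies
$$\phi:\mathcal F_\bullet\dashrightarrow\mathcal F'_\bullet,\qquad\psi:\mathcal F_\bullet\oplus\mathcal Ou\dashrightarrow\mathcal F'_\bullet\oplus\mathcal Ou.$$
Put $\gamma=(\phi\oplus1)^{-1}\psi$. The coefficients of its characteristic polynomial, and the functions $h(\gamma^ju,u)$ for $0\le j\le n$, have bounded poles. They are the same for all terms of the chain. So they form a Frobenius-fixed $S$-point of a finite-dimensional $k$-vector space, and are locally constant on $S$. This defines an invariant $a$.

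The flag argument in Lemma 4.1 shows that the Gram determinant of $u,\gamma u,\dots,\gamma^nu$ is a non-zero element of $F'$. These vectors therefore identify all the bundles with families of lattices in $V$, compatibly with modifications and Frobenius.

A term of the chain is now the same as a point of $\prod_yQ_y$ that is self-dual at the inert places. At a split place, the lattices at $\bar y$ are the duals of those at $y$. By Lemma 4.1, this is a self-linked ideal of $Y_a'$.

Near a leg, two consecutive lattices are nested with quotient $L_i$. Both are $R$-stable, so $L_i$ is supported on a point of $Y_a'(S)$ above the leg. Hence modifications of bundles correspond to modifications of ideals, with the same line bundles $L_i$. This proves the first assertion. Since $B_v=0$, no leg lies over $\nu(v)$.

It remains to compare virtual tangent classes. On $(\mathcal I^r_{\bar k})_{\mathrm{red}}$ each leg $x$ is locally constant. The fibers at $x$ of all our bundles have trivial $K$-class, because each bundle contains a constant lattice $\mathcal E^-$ and $\mathcal E/\mathcal E^-\cong\mathcal E(-x)/\mathcal E^-(-x)$. One of $\phi,\psi$ is an isomorphism near $x$, so the quotient lines of $\mathcal F_\bullet$ and $\mathcal F'_\bullet$ are isomorphic. Call them $L$.

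Each leg therefore contributes $nL$ to the tangent class of $\mathrm{Sht}^r_n$, and $(n+m)L-1$ to that of $\mathrm{Sht}^r_G$. For a factor of rank $j$, the zero locus of (4.1) has class
$$1+2(jL-1)-(j-L^{-1})L=jL.$$
So each leg also contributes $(n+m)L-1$ to the tangent class of the Hecke correspondence. Its contribution to $T^{\mathrm{vir}}$ is
$$2nL-\bigl((n+m)L-1\bigr)=1-L.$$
Now apply (2.1). ∎

## 5. Comparison with the relative trace formula

We define $\mathbb J$ in §5.1 and prove Theorem 1.1 in §5.2.

### 5.1. The distribution

Let $\mathcal X^0$ be the groupoid of pairs $(\mathcal G_n,\mathcal G_m)$ of vector bundles on $C'$, of ranks $n$ and $m$, with a rank one direct summand of $\mathcal G_m|_{\Sigma'}$. Let $\mathcal X$ be obtained by adding full flags of both bundles at $v$ and $\bar v$.

Consider pairs $(\mathcal V_n,\mathcal V_m)$ of bundles on $C$, with a rank one summand of $\mathcal V_m|_\Sigma$ and full flags at $\nu(v)$. They map to $\mathcal X$ by pullback. Let $\Theta$ be the push-forward of the function $\eta(\det\mathcal V_m)$. Since $m$ is even, $\Theta$ is invariant under twisting by $\mathrm{Pic}(C)^2$.

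For a function $\Phi$ on $\mathcal X$, put
$$Z(\Phi,s)=\sum_{\mathcal G}\Phi(\mathcal G,\mathcal G\oplus\mathcal Ou)\,q^{-s\deg\mathcal G}.$$
Here $\mathcal G$ has rank $n$ and flags at $v$ and $\bar v$. We give $\mathcal G\oplus\mathcal Ou$ the summand spanned by $u$, the first flag at $v$, and the second flag at $\bar v$.

The operator $T_{D,D'}$ acts on functions by summing over enlargements of $\mathcal G_n$ and $\mathcal G_m$ with quotients isomorphic to $\mathcal O_D$ and $\mathcal O_{D'}$. Define
$$\mathbb J(T,s)=Z(T\Theta,s).$$

### 5.2. The orbit expansion

**Proposition 5.1.** *The sum defining $\mathbb J(T_{D,D'},s)$ is finite, and*
$$\varepsilon\,q^{ns\deg\Sigma}\,\mathbb J(T_{D,D'},s)=\sum_a\sum_{Z\subset Y_a}\eta(Z)\,q^{(\deg Y_a-2\deg Z)s}.$$

*Proof.* The distribution counts diagrams
$$\mathcal G\hookrightarrow\nu^*\mathcal V_n,\qquad\mathcal G\oplus\mathcal Ou\hookrightarrow\nu^*\mathcal V_m$$
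with cokernels $\mathcal O_D$ and $\mathcal O_{D'}$, compatible with the level structures. The weight of a diagram is $\eta(\det\mathcal V_m)q^{-s\deg\mathcal G}$.

The generic fiber of $\mathcal G\oplus\mathcal Ou$ has two conjugations $\sigma_1$ and $\sigma_2$, coming from $\mathcal V_n\oplus\mathcal O_Cu$ and from $\mathcal V_m$. Put $\gamma=\sigma_1\sigma_2$, and let $\lambda$ be the $u$-coordinate. At $v$, the map $\gamma$ carries the first flag to the second, so $u$ is cyclic. We obtain an invariant $a$, for which $\sigma_1$ is the conjugation of $V$. In particular the diagram has no automorphisms.

At a chosen place put $\mathcal F=\mathcal G_y$ and $\mathcal F'=\sigma_1\mathcal G_{\bar y}$. Then $(\nu^*\mathcal V_n)_y=\mathcal F'$ and $(\nu^*\mathcal V_m)_y=\gamma^{-1}\Lambda'$. So a diagram with invariant $a$ is exactly a point of $\prod_yQ_y(k)$ that is conjugation-stable at the inert places. By Lemma 4.1, this is an ideal $J$ of $Y_a$. Let $Z$ be the subscheme defined by $\mathrm{Ann}\,J$. It has the same local lengths as $J$.

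*The degree.* View $\mathcal G$ and $\mathcal G^\dagger$ as lattices in $(W,h)$. At a chosen place, the relative length of $\mathcal G_y$ over $\mathcal G^\dagger_y$ is the length of the ideal minus its colength. For $y\notin\Sigma'$, this is the identity
$$[\Lambda:\Lambda'^\perp]=[\Lambda:R]-[R^\perp:\Lambda'].$$
For $y\in\Sigma'$, it holds because $\Lambda^-$ and $\Lambda^+$ are dual. The relative length at $\bar y$ is the same. Hence
$$\deg\mathcal G-\deg\mathcal G^\dagger=2(2\deg Z-\deg Y_a).$$
Since $\deg\mathcal G+\deg\mathcal G^\dagger=2n\deg\Sigma$, we obtain
$$\deg\mathcal G=n\deg\Sigma+2\deg Z-\deg Y_a.$$

*The sign.* We have $\sigma_2(t^i)=t^{-1-i}$. So the trivial bundle with basis $t^i$, for $-m/2\le i<m/2$, descends under $\sigma_2$ to $(\nu_*\mathcal O_{C'})^{m/2}$. At an inert place this bundle is the lattice $\mathcal O[t]$. By (4.3), its colength in $\Lambda$ is $\mathrm{length}\,Z+n\,\mathrm{ord}\,\Sigma$ at that place. Therefore
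$$\eta(\det\mathcal V_m)=\eta(\det\nu_*\mathcal O_{C'})^{m/2}\,\eta(\Sigma)^n\,\eta(Z)=\varepsilon\,\eta(Z).\qquad∎$$

*Proof of Theorem 1.1.* Combine Theorem 3.1, Proposition 4.2 and Proposition 5.1. The involution $\mathrm{Ann}$ negates $\deg Y_a-2\deg Z$, and by (4.4) it negates $\eta(Z)$. So the terms with even $r$ vanish. ∎

## 6. Derivatives of $L$-functions

We construct projectors in §6.1, compute the contribution of $\Pi$ in §6.2, and estimate the local factor in §6.3. Together these prove Theorem 1.3.

### 6.1. Projectors

Call $T\in\mathbb T$ a *projector onto $\Pi$* if it sends every $\mathrm{Pic}(C)^2$-invariant function on $\mathcal X$ to its orthogonal projection to $\Pi$. This projection is defined because cusp forms have finite support modulo $\mathrm{Pic}(C)^2$.

**Lemma 6.1.** *A projector onto $\Pi$ exists.*

*Proof.* Fix $j\in\{n,m\}$. Up to twists by powers of $|\det|$, only finitely many cuspidal representations $\rho$ of rank less than $j$ occur in cuspidal supports at our level. Write $a_w$ for the sum of the Satake parameters at $w$.

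By [La], these $\rho$ and $\Pi_j$ correspond to irreducible pure local systems. The local system of $\Pi_j$ shares no geometric constituent with that of any $\rho$, since otherwise the two would be twists of each other.

Let $N$ be large and sufficiently divisible. By Deligne's orthogonality relations, the trace functions of distinct geometric constituents are linearly independent on $C'(\mathbb F_{q^N})$. This remains true after discarding the $O(q^{N/2})$ points that do not lie over split places of degree $N$. So there are constants $c_w$, indexed by these places, with
$$\sum_wc_wa_w(\rho)=0\ \text{ for all }\rho,\qquad\sum_wc_wa_w(\Pi_j)\ne0.$$

All the $w$ have the same degree, so the first identity also holds for every twist of $\rho$. Let $T_w$ be the elementary Hecke operator on the factor $\mathrm{GL}_j$. Then $\sum c_wT_w$ kills the cuspidal part of every proper constant term in this variable. Its image therefore consists of functions that are cuspidal in this variable [MW, I.3].

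Take the product of these operators for $j=n$ and $j=m$, using different values of $N$. Finitely many cuspidal representations other than $\Pi$ remain. Split places have density one in $F'$, so each of them differs from $\Pi$ in an eigenvalue of some $T_w$, at a place not yet used. Multiply by $T_w$ minus that eigenvalue. After rescaling we obtain a projector. ∎

### 6.2. Periods of the newform

Let $\varphi$ span the line of functions on $\mathcal X^0$ belonging to $\Pi$. Let $Z^0$ be the analogue of $Z$ without flags. The essential vector of $\Pi_m$, paired with the spherical vector of $\Pi_n$, computes the local $L$-factor at every place [JPSS, Ma]. So we can scale $\varphi$ to have
$$Z^0(\varphi,s)=q^{nm(g'-1)s}L(s+\tfrac12,\Pi_n\times\Pi_m).\tag{6.1}$$
The power of $q$ comes from the conductor of the additive character. Define
$$\mathrm{FR}(\varphi)=\sum_{(\mathcal V_n,\mathcal V_m)}\varphi(\nu^*\mathcal V_n,\nu^*\mathcal V_m)\,\eta(\det\mathcal V_m),\qquad\beta_\Pi=\varepsilon\,\frac{\overline{\mathrm{FR}(\varphi)}}{\langle\varphi,\varphi\rangle}.\tag{6.2}$$
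The sum and the Petersson norm are taken without flags and modulo $\mathrm{Pic}(C)^2$.

**Lemma 6.2.** *We have $\beta_\Pi\ne0$.*

*Proof.* For each factor of $\Pi$, the period is a non-zero multiple of the residue at $s=1$ of Flicker's integral [Fl]. Away from $\Sigma$, that integral unfolds to the Asai $L$-function, up to a non-zero monomial. So it is enough to see that the local integrals of $\Pi_m$ at $\Sigma$ do not vanish at $s=1$.

At $z\in\Sigma$, take as Schwartz function the indicator of $(0,\dots,0,1)+\varpi\mathcal O_z^m$. The values of the essential Whittaker function on the torus are given by Schur polynomials in the inverse roots $\xi$ of the local standard $L$-factor [Ma]. There are at most $m-1$ of these, and $|\xi|\le1$ by temperedness [La].

Up to a non-zero monomial, the local integral is $\sum_\mu s_\mu(-\xi)q_z^{-s|\mu|}$ if $z$ is inert, and $\sum_\mu s_\mu(\xi)s_\mu(\xi')q_z^{-s|\mu|}$ if $z$ splits. By the Littlewood and Cauchy identities, both converge at $s=1$ to non-zero products. ∎

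Put $\pi=\Pi_v=\pi_n\boxtimes\pi_m$. This is a tempered unramified representation, and $\Pi_{\bar v}\cong\bar\pi$. Let $I=I_n\times I_m\subset K=K_n\times K_m$ be the Iwahori and maximal compact subgroups. Let $e_0$ be a unit spherical vector.

Let $\ell_s$ be the local Rankin–Selberg integral on $\pi$, divided by its value on $e_0$. It takes values in $\mathbb C[q_v^{\pm s}]$. Evaluating it at the first and second flags gives functionals $\ell_{1,s},\ell_{2,s}$ on $\pi^I$. Define $\ell^\vee_{j,s}$ on $\bar\pi^I$ in the same way. Put
$$\alpha_v(s)=\frac{q_v-1}{q_v^m-1}\sum_e\ell_{1,s}(e)\,\ell^\vee_{2,s}(\bar e),\tag{6.3}$$
where $e$ runs over an orthonormal basis of $\pi^I$.

**Proposition 6.3.** *If $T$ is a projector onto $\Pi$, then*
$$\varepsilon\,q^{ns\deg\Sigma}\,\mathbb J(T,s)=\beta_\Pi\,\alpha_v(s)\,\mathcal L(s,\Pi).$$

*Proof.* The functions on $\mathcal X$ belonging to $\Pi$ form the space $\pi^I\otimes\bar\pi^I$, with $\varphi=e_0\otimes\bar e_0$. The period $\mathrm{FR}$ is invariant under the diagonal group at $\nu(v)$. So on this space it is $\mathrm{FR}(\varphi)$ times the canonical pairing.

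Adding flags multiplies the three sums as follows: $\mathrm{FR}$ by $[K:I]$, the Petersson product by $[K:I]^2$, and the Rankin–Selberg sum by $[K_n:I_n]^2$. Hence
$$T\Theta=\frac{\overline{\mathrm{FR}(\varphi)}}{[K:I]\,\langle\varphi,\varphi\rangle}\sum_ee\otimes\bar e,\qquad Z(e\otimes\bar e,s)=[K_n:I_n]^2\,Z^0(\varphi,s)\,\ell_{1,s}(e)\,\ell^\vee_{2,s}(\bar e).$$
Now use (6.1) and $[K_n:I_n]/[K_m:I_m]=(q_v-1)/(q_v^m-1)$. ∎

### 6.3. The local factor

In this subsection $n\ge3$, we write $q$ for $q_v$, and implied constants depend only on $n$. Put $H=\mathrm{GL}_n(F'_v)$ and $\ell_j=\ell_{j,0}$. By multiplicity one [AAG], $\ell_0$ spans $\mathrm{Hom}_H(\pi,\mathbb C)$, and $\ell^\vee_{2,0}(\bar e)=\overline{\ell_2(e)}$.

**Proposition 6.4.** *We have $\sum_e\ell_1(e)\overline{\ell_2(e)}=1+O(q^{-1/2})$.*

*Proof.* View flags as periodic lattice chains, with the lattice itself at index $0$. Both flags arise by inserting a step for $u$ into the chain of rank $n$. In the second chain, the steps next to the vertex $0$ are the step for $u$ and the first step of $F_\bullet$. Exchanging them gives a third chain, and hence a third functional $\ell_3$.

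*Step 1: the norms of $\ell_1,\ell_2,\ell_3$ are $O(1)$.* Let $l_d$ be the length function on the extended affine Weyl group of $\mathrm{GL}_d$, and put $N_d=d(d-1)/2$. Let $e_{I_d}$ be the Iwahori projector. On every tempered representation,
$$\|e_{I_d}we_{I_d}\|\le(1+l_d(w))^{N_d}\,q^{(N_d-l_d(w))/2}.\tag{6.4}$$
Indeed, on the regular representation of the Hecke algebra, each normalized generator is a permutation plus $q^{1/2}-q^{-1/2}$ times a coordinate projection. Expand the product along a reduced word. The normalized structure constants have degree at most $N_d$ in $q^{1/2}-q^{-1/2}$ [Lu, Theorem 7.2]. So terms with more than $N_d$ projections vanish, which gives (6.4).

Let $x$ be a unit vector fixed by the Iwahori subgroup of one of the three chains. This subgroup contains the diagonal $I_n$. Give $K_n$ volume one, and split $\int_H|\langle hx,x\rangle|\,dh$ into the cells $I_nwI_n$. Such a cell has volume at most $q^{l_n(w)-N_n}$.

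Apply (6.4) to $\pi_n$. For $\pi_m$, apply it both to $\pi_m$ and to its restriction to $H$, which is also tempered. Up to a polynomial in the length, the cell contributes at most
$$\min\bigl(1,\ q^{(n+l_n(w)-l_m(w))/2}\bigr).$$
If $w$ has translation part $\mu$, then $l_m(w)-l_n(w)\ge\sum_i|\mu_i|-O(1)$. So the integral is $O(1)$.

The form $\int_H\langle hx,x'\rangle\,dh$ is $H$-invariant in each variable. It therefore equals $c\,\ell_0(x)\overline{\ell_0(x')}$, with $c=\int_H\langle he_0,e_0\rangle\,dh$. By Macdonald's bound on spherical functions, the Cartan cell of $\mu\ne0$ contributes at most a polynomial in $\mu$ times $q^{-\sum|\mu_i|/2}$ to $c$. So $c=1+O(q^{-1/2})$, and Step 1 follows.

*Step 2: relations.* Let $p_i$ (for $i\in\mathbb Z/n$) and $p_i'$ (for $i\in\mathbb Z/m$) be the projectors that average over the $i$-th vertex of the chain, in $\pi_n$ and $\pi_m$ respectively. Then
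$$\ell_1p_i=\ell_1p'_{i+1},\qquad\ell_2p_i=\ell_2p'_i\qquad(1\le i\le n-1),\tag{6.5}$$
$$\ell_3p_0=\ell_3p'_n,\qquad\ell_2p'_0=\ell_3p'_0.\tag{6.6}$$
In each of the first three identities, both projectors are averages over the same parahoric subgroup of $H$, and $\ell_0$ is $H$-invariant. The last identity holds because the two chains differ only at the vertex $0$.

*Step 3: the main term.* In a unitary principal series of $\mathrm{GL}_d$, take the orthonormal basis $(f_w)_{w\in S_d}$ of Iwahori-fixed vectors supported on single cells. The projector at the vertex $i$ pairs these vectors. On each pair it is the projection onto a unit vector whose coordinates have squared absolute values $q/(q+1)$ and $1/(q+1)$.

So, up to $O(q^{-1/2})$, this projector is diagonal. It fixes $f_w$ if $w(i)>w(i+1)$, with indices read modulo $d$, and kills $f_w$ otherwise. The set of these cyclic descents $i$ is never empty. It contains $\{1,\dots,d-1\}$ only for the longest permutation.

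Let $f=f_w\otimes f_{w'}$ have descent sets $\Delta$ and $\Delta'$. By Step 1 and (6.5), $\ell_1(f)\overline{\ell_2(f)}=O(q^{-1/2})$ unless
$$i\in\Delta\iff i\in\Delta'\iff i+1\in\Delta'\qquad(1\le i\le n-1).$$
This leaves two cases.

If $\Delta=\Delta'=\{0\}$, then (6.6) gives, modulo $O(q^{-1/2})$,
$$\ell_2(f)\equiv\ell_2(p_0'f)=\ell_3(p_0'f)\equiv\ell_3(p_0f)=\ell_3(p'_nf)\equiv0.$$

Otherwise $w$ and $w'$ are both longest. Then, up to a phase, $f=e_0+O(q^{-1/2})$. Since $\ell_1(e_0)=\ell_2(e_0)=1$, this term is $1+O(q^{-1/2})$. ∎

*Proof of Theorem 1.3.* A projector exists by Lemma 6.1. The formula is Theorem 1.1 combined with Proposition 6.3. The assertions on the constants are Lemma 6.2 and Proposition 6.4. ∎
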